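# The Assignment Problem with Real Costs in Almost-Quadratic Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a Las Vegas algorithm that solves the $n\times n$ assignment problem with arbitrary real costs in $n^{2+o(1)}$ time. It only adds, subtracts and compares costs, and it is strongly polynomial. This improves the $O(n^3)$ bound of the Hungarian method and is optimal up to the factor $n^{o(1)}$. The bound extends to transportation and transshipment with real costs and polynomially bounded integer demands, and to rank-maximal matching. The main tool is a version, for dual potentials, of the hierarchical graph decomposition that Chatterjee, Henzinger and Loitzenbauer used for parity games.

## 1. Introduction

The *transportation problem* has a vertex set $V=A\sqcup B$ with $|V|=n$, edge set $E=A\times B$, and costs $c:E\to\mathbb R$. It also has integer demands $b(v)$ that are negative on $A$, positive on $B$, sum to zero, and satisfy $|b(v)|\le U$. A *flow* is a vector $x\ge0$ whose inflow minus outflow at each vertex $v$ is $b(v)$. We seek a flow of minimum cost. The *assignment problem* is the case $U=1$.

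### Previous results

Kuhn's Hungarian method [16] was implemented in $O(n^3)$ operations by Dinic and Kronrod, Tomizawa, and Edmonds and Karp [9]. Fredman and Tarjan [11] obtained $O(mn+n^2\log n)$ for graphs with $m$ edges. Orlin [18] solves transportation and transshipment in $O(n\log n\,(m+n\log n))$ operations. To my knowledge, no $O(n^{3-\epsilon})$ bound independent of the costs was known for assignment, even with randomization.

Faster algorithms are known for integer costs bounded by $C$. Gabow and Tarjan [12] achieve $O(m\sqrt n\log(nC))$ for assignment, and almost-linear minimum-cost flow algorithms [2, 6] achieve $m^{1+o(1)}\log C$. Neither bound is subcubic on dense graphs once $\log C\ge n$, and neither applies to real costs.

There has been recent progress on two neighbouring problems with real data.

* Shortest paths with negative real weights reduce to assignment. After Fineman's breakthrough [10], they were solved in $n^{2+o(1)}$ time and then in $m^{1+o(1)}$ time [13].
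* Dadush, Orlin, Sidford and Végh [8] solve bipartite $b$-matching with real capacities, but no costs, in $n^{\omega+o(1)}$ time.

### New result

We use a randomized word RAM with $O(\log n)$-bit words and additional real registers. Reals can be copied, added, subtracted and compared at unit cost.

**Theorem 1.** *A Las Vegas algorithm solves the transportation problem in expected time $n^{2+o(1)}\log(2U)$. It returns an integral optimal flow and an optimal dual solution. Every real number it computes is an integer combination of the costs with coefficients of size $n^{O(1)}$. In particular, the assignment problem has a strongly polynomial algorithm with expected time $n^{2+o(1)}$.*

The exponent is optimal, since a correct assignment algorithm must read every cost outside the matching it returns. Section 6 gives further consequences.

### The idea

Chatterjee, Henzinger and Loitzenbauer [5], building on [4, 14], use the following observation. A vertex with $k$ out-neighbours has one outside any set of fewer than $k$ vertices. Small traps in a game are therefore visible in a subgraph with $O(nk)$ edges. They use these subgraphs for $k=2,4,8,\dots$, and pay for level $k$ by removing $\Omega(k)$ vertices.

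We apply this to the unknown set of vertices at which an estimate of the optimal dual solution is wrong. Suppose that set has fewer than $k$ elements. A vertex with $k$ apparently tight edges then has a correctly estimated neighbour, which bounds its own error in one direction. This one-sided bound lets us replace the edges between such vertices by a star. The resulting network has $kn^{1+o(1)}$ arcs and nearly the same optimal dual solution (Section 4).

Two further ingredients are needed. Section 3 constructs estimates that need only $n^{1+o(1)}$ corrections in total, however many scales the costs span. Section 5 gives a recursion, shaped like the half-GCD algorithm, in which a level-$k$ network pays for $k$ corrections.

We also borrow cost rounding and approximate optimality from Tardos [19]. Our clustering uses random orders as in [3, 7, 17]. Random choices are used to limit changes under edge deletions, as in dynamic spanners [1].

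Apart from textbook facts, the only result we assume is the following.

**Integer solver** ([2, Theorem 1.1]). *A deterministic algorithm computes an exact minimum-cost flow in time $m^{1+o(1)}\log U\log C$ on an $m$-edge graph with integer demands and capacities bounded by $U\ge2$ and integer costs bounded by $C\ge2$ in absolute value.*

As usual, the flow can be taken to be integral. Our networks are acyclic and uncapacitated, so we give the solver the total supply as every capacity.

## 2. Approximate potentials

Assume that $n$ exceeds a suitable constant. Smaller instances can be solved by trying all spanning trees. Set
$$h=2\lceil\sqrt{\log_2 n}\rceil,\qquad R=\lceil5n^{2/h}\ln n\rceil,\qquad L=Rh,\qquad N=16nL .$$
Both $L$ and $(1+\ln n)^h$ are $n^{o(1)}$, and $N\ge16h$.

A *potential* is a function $p:V\to\mathbb R$. Its reduced costs are $c^p(uv)=c(uv)+p(u)-p(v)$. It is *optimal* if $c^p\ge0$ and some flow uses only *tight* edges, those with $c^p=0$. Every such flow has minimum cost, and an optimal potential exists by LP duality. Write
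$$\|p\|=\max_{v\in V}p(v)-\min_{v\in V}p(v).$$
The *tree potential* of a tree makes all its arcs tight and vanishes at one chosen vertex.

### Removing degeneracy

We use a standard perturbation. Fix $a\in A$. Let $b'(a)=nb(a)-(n-1)$, and let $b'(v)=nb(v)+1$ for $v\ne a$. These demands sum to zero and have the same signs as $b$. For every $Y\subseteq V$,
$$b'(Y)\equiv|Y|\pmod n,\qquad |b'(Y)-nb(Y)|\le n-1 .$$

An uncapacitated digraph carries a flow if and only if every vertex set with no entering arc has demand at most zero. Since $b'(Y)\le0$ implies $b(Y)\le0$, a potential that is optimal for $b'$ is also optimal for $b$. We therefore replace $b$ by $b'$ and assume
$$b(Y)\ne0\quad\text{whenever }\emptyset\ne Y\subsetneq V.\tag{1}$$

For the analysis, fix an optimal potential $p^*$. Define the *slack* of an edge and the *error* of a potential by
$$r(e)=c^{p^*}(e)\ge0,\qquad \operatorname{err}(p)=\|p-p^*\|.$$
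Then $|c^p(e)-r(e)|\le\operatorname{err}(p)$ for all $e\in E$.

### Networks

Greedily compute one flow whose support $E_0$ has fewer than $n$ edges. A *network* $H$ has at most $N$ vertices: those of $V$, and some *hubs* of demand zero. Its arcs are

* a subset of $E$ containing $E_0$, with the original costs;
* arcs from $A$ to hubs and from hubs to $B$, with real costs.

Every hub must have an entering arc. A network is acyclic and has a flow. By (1), the support of any flow has a weakly connected component containing all of $V$.

A *route* is an arc from $A$ to $B$, or a two-arc path through a hub. Every flow is a nonnegative combination of routes. The reduced cost of a route depends only on the potential on $V$.

A function $y$ on the vertices of $H$ is *$\varepsilon$-optimal* if $c^y\ge-\varepsilon$ on all arcs and some flow uses only arcs with $c^y\le\varepsilon$. We extend a potential $p$ to each hub $z$ by
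$$p(z)=\min_{uz\in H}\bigl(p(u)+c(uz)\bigr).$$
Let $\operatorname{gap}_H(p)$ be the least $\varepsilon\ge0$ for which this extension is $\varepsilon$-optimal.

**Lemma 2.** *Let $p,p'$ be potentials and let $\varepsilon\ge0$.*

*(a) $\operatorname{gap}_H(p)\le\operatorname{gap}_H(p')+\|p-p'\|$.*

*(b) If both gaps are at most $\varepsilon$, then $\|p-p'\|\le2N\varepsilon$.*

*(c) Suppose that under $p$ every route has reduced cost at least $-\varepsilon$, and some flow is a nonnegative combination of routes of reduced cost at most $\varepsilon$. Then $\operatorname{gap}_H(p)\le2\varepsilon$.*

*Proof.* (a) At a hub, $p-p'$ lies between its minimum and its maximum on $V$. So the two reduced costs of any arc differ by at most $\|p-p'\|$.

(b) Suppose not, and sort the at most $N$ values of $p-p'$ on the vertices of $H$. Two consecutive values differ by more than $2\varepsilon$ and have vertices of $V$ on both sides. Let $Y$ be the upper side.

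Every arc leaving $Y$ has $c^p>c^{p'}+2\varepsilon\ge\varepsilon$. The flow that witnesses the gap of $p$ avoids these arcs, so $b(Y\cap V)\ge0$. Every arc entering $Y$ has $c^{p'}>c^p+2\varepsilon\ge\varepsilon$, so likewise $b(Y\cap V)\le0$. This contradicts (1).

(c) Arcs entering hubs have nonnegative reduced cost. An arc $zv$ leaving a hub has the same reduced cost as the route $uzv$, where $u$ attains the minimum defining $p(z)$. Hence every arc has reduced cost at least $-\varepsilon$. On a route of reduced cost at most $\varepsilon$, each arc therefore has reduced cost at most $2\varepsilon$. ∎

**Lemma 3.** *Given a network $H$ with $s$ arcs and a potential $p$, we can compute $\operatorname{gap}_H(p)$ and a potential $p'=\mathrm{Refine}(H,p)$ with*
$$\operatorname{gap}_H(p')\le\operatorname{gap}_H(p)/N^9 .$$
*This takes $O(\log n)$ solver calls on $H$ with integer costs of size $n^{O(1)}$, and $s\log^{O(1)}n$ further operations.*

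*Proof.* Sort the reduced costs. By binary search, find the least $\lambda$ such that the arcs with $c^p\le\lambda$ carry a flow. Each test is one solver call, with cost $0$ on these arcs and cost $1$ on the others. The gap is $\varepsilon=\max\{0,\lambda,-\min_e c^p(e)\}$. If $\varepsilon=0$, return $p$.

Otherwise let $D=4N^{10}$, and define
$$\hat c(e)=\min\{\lceil Dc^p(e)/\varepsilon\rceil,\ ND\}\in[-D,ND].$$
These integers can be found by doubling and binary search, without division. Compute a minimum-cost flow $\hat x$ for $\hat c$. Take a spanning tree of the component of its support that contains $V$. Return the tree potential, for the real costs $c$, restricted to $V$.

We first show that $\hat x$ uses no arc $e$ with $\hat c(e)=ND$. There is a flow $x$ that uses only arcs with $\hat c\le D$. If $\hat x(e)>0$, the circulation $\hat x-x$ contains a simple cycle traversing $e$ forwards, with $\hat x>x$ on its forward arcs and $x>\hat x$ on its backward arcs. Every other arc contributes at least $-D$ to the signed cost of this cycle. That cost is thus at least $ND-(N-1)D>0$. Subtracting a small multiple of the cycle improves $\hat x$, a contradiction.

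Let $\pi$ be an optimal dual solution for $\hat c$. Put $\eta=\varepsilon/D$ and $y=p+\eta\pi$. On all arcs we have $c^p\ge\eta\hat c-\eta$, so $c^y\ge-\eta$. On the support of $\hat x$ we have $c^p\le\eta\hat c$, so $c^y\le0$.

Summing along tree paths gives $\|p'-y\|\le N\eta$. Under $p'$, every route therefore has reduced cost at least $-(N+2)\eta$, and the routes used by $\hat x$ have reduced cost at most $N\eta$. Lemma 2(c) gives $\operatorname{gap}_H(p')\le4N\eta=\varepsilon/N^9$. ∎

## 3. Estimates that rarely change

For $\theta\in[0,\infty]$, let $G_\theta$ be the undirected graph on $V$ formed by the edges of slack at most $\theta$. These graphs are nested, and each is connected because it contains the support of a flow. The algorithm initially knows only $G_\infty$. The family does not depend on any random choice.

### Least walks

A *walk of length $i$* is a sequence $(v_0,\dots,v_i)$ in which consecutive vertices are equal or adjacent. Its *root* is $v_0$.

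For each $j\in\{1,\dots,R\}$, choose $h+1$ uniformly random linear orders of $V$, numbered $0,\dots,h$. All these orders are independent. For a fixed $j$, compare walks of equal length lexicographically, using order number $s$ at position $s$.

An *index* is a pair $\ell=(j,i)$ with $1\le i\le h$, so there are $L$ indices. Let $W_\ell(v)$ be the least walk of length $i$ in $G_\theta$ that ends at $v$. With $W_{j,0}(v)=(v)$, we have
$$W_{j,i}(v)=\Bigl(\min_{w=v\text{ or }wv\in G_\theta}W_{j,i-1}(w)\Bigr)\text{ followed by }v.\tag{2}$$

For each index, vertices whose walks have the same root form a *cluster*. The *home* of an edge is the first index, if there is one, at which its two ends lie in the same cluster.

A pair $(\ell,v)$ *changes at* $t>0$ if its least walk in $G_t$ differs from its least walk in the graph of edges with slack less than $t$. Our measure of progress is
$$\mu(\delta,\theta]=\#\{(\ell,v,t):(\ell,v)\text{ changes at }t\in(\delta,\theta]\}+\frac{\#\{e:r(e)\in(\delta,\theta]\}}{n}.$$
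It is additive over adjacent intervals. Let $k_0$ be the least power of two that is at least $20nL(1+\ln n)^h$. Then $k_0=n^{1+o(1)}$.

**Lemma 4.** *With probability at least $0.9-1/n$, both of the following hold.*

*(i) $\mu(0,\infty]<k_0$.*

*(ii) For every $\theta$, every edge of $G_\theta$ has a home with respect to the least walks of $G_\theta$.*

*Proof.* (i) Consider a fixed chain of nonempty subsets of $V$. Extend it to a chain that adds one element at a time. Under a random order, the $s$-th element added is a new minimum with probability $1/s$. So the expected number of distinct minima is at most $1+\ln n$.

We claim that a fixed chain of nonempty subsets of $V^i$ has at most $(1+\ln n)^i$ distinct lexicographic minima in expectation. The sets of first symbols form a chain, so in expectation at most $1+\ln n$ first symbols occur in the minima. Condition on the first order. For each such symbol, the nonempty sets of suffixes following it form a chain that is independent of the remaining orders. The claim follows by induction on $i$.

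Apply the claim to the walks of length $i$ ending at $v$, with their last vertex omitted. As edges disappear, the least walk only increases, so it never returns to an earlier value. Thus
$$\mathbb E\,\mu(0,\infty]\le nL(1+\ln n)^h+n\le k_0/10 .$$
By Markov's inequality, (i) fails with probability at most $0.1$.

(ii) Fix $G_\theta$ and an edge $uv$ of it. Let $\mathrm{Ball}(u,i)$ be the set of vertices within distance $i$ of $u$. The root of $W_{j,i}(u)$ is the first vertex of this ball in order number $0$.

The intersection of $\mathrm{Ball}(u,i)$ and $\mathrm{Ball}(v,i)$ contains $\mathrm{Ball}(u,i-1)$. Their union lies in $\mathrm{Ball}(u,i+1)$. So the two roots agree with probability at least
$$|\mathrm{Ball}(u,i-1)|\,/\,|\mathrm{Ball}(u,i+1)| .$$
The product of these ratios over $i=1,3,\dots,h-1$ is at least $1/n$, so one ratio is at least $n^{-2/h}$. All $R$ values of $j$ fail with probability at most $n^{-5}$. There are at most $n^4$ choices of a graph and an edge, so a union bound finishes the proof. ∎

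### References and keys

The *reference* $q_\ell(v)$ is the signed cost of the walk $W_\ell(v)$. A step from $A$ to $B$ along $e$ contributes $c(e)$, a step from $B$ to $A$ contributes $-c(e)$, and a stationary step contributes $0$.

The reference estimates the optimal potential of $v$ relative to the root of its walk. The discrepancy
$$d_\ell(v)=p^*(v)-p^*(\text{root})-q_\ell(v)$$
is a signed sum of the slacks of the at most $h$ edges of the walk.

If $uv\in A\times B$ has home $\ell$, its *key* is $\kappa(uv)=c(uv)+q_\ell(u)-q_\ell(v)$. Since the two roots agree,
$$r(uv)=\kappa(uv)+d_\ell(u)-d_\ell(v).\tag{3}$$

### States

A *state* consists of

* for each pair $(\ell,v)$ with $\ell=(j,i)$, a walk of length $i$ in $G_\infty$ ending at $v$, together with its reference;
* a set of *stored edges*, each with a home and a key determined by these walks.

The stored edges are kept in a balanced search tree ordered by $|\kappa|$, with ties broken in a fixed way. Each pair $(\ell,v)$ also has a doubly linked list, with a length counter, of the stored edges at $v$ with home $\ell$.

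The *true state* $S_\theta$ has the least walks of $G_\theta$ and stores exactly the edges of $G_\theta$. It exists when Lemma 4(ii) holds, which we assume in all statements about true states. The algorithm may also build states that are not true. **All time bounds below hold for arbitrary states.**

## 4. The sparse networks

Given a state $S$ and an integer $k\ge1$, let $X$ consist of the $nk$ stored edges of largest $|\kappa|$, or all stored edges if there are fewer. Call the remaining stored edges *flat*.

A vertex $v$ is *heavy at $\ell$* if at least $k$ flat edges at $v$ have home $\ell$. Otherwise it is *light at $\ell$*. The network $H(S,k)$ contains:

1. the edges of $E_0\cup X$;
2. every flat edge with an end that is light at the edge's home;
3. a hub $z$ for each index $\ell$ and each cluster of $\ell$ that contains a heavy vertex of $A$. The hub has an arc $uz$ of cost $-q_\ell(u)$ from each heavy $u\in A$ in the cluster. It has an arc $zv$ of cost $q_\ell(v)$ to each heavy $v\in B$ in the cluster.

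This network has at most $n+nL\le N$ vertices and at most $4nLk$ arcs. It can be built in $kn^{1+o(1)}$ time: temporarily remove $X$ from the lists, and then read the lists of length less than $k$.

The construction does not use the number $\delta$ in the next lemma.

**Lemma 5.** *Let $0\le\delta\le\theta$ and $\mu(\delta,\theta]<k$. In the state $S_\theta$, call a pair $(\ell,v)$ stale if its walk contains an edge of slack greater than $\delta$. Then:*

*(a) fewer than $k$ pairs are stale;*

*(b) every flat edge has $|\kappa|\le(2h+1)\delta$;*

*(c) the network $H=H(S_\theta,k)$ satisfies $\operatorname{gap}_H(p^*)\le N\delta$.*

*Proof.* The walk of a stale pair does not exist in $G_\delta$, so the pair changes somewhere in $(\delta,\theta]$. Let $s$ be the number of stale pairs, and let $s'$ be the number of stored edges of slack greater than $\delta$. Then $s+s'/n<k$. This proves (a).

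A pair that is not stale has $|d_\ell(v)|\le h\delta$. By (3), a stored edge with $|\kappa|>(2h+1)\delta$ has slack greater than $\delta$ or has an end that is stale at its home. There are at most $s'+ns<nk$ such edges, so they all lie in $X$. This proves (b).

For (c), let $u\in A$ be heavy at $\ell$. Its flat edges with home $\ell$ lead to at least $k$ distinct vertices. By (a), one of these vertices, say $w$, is not stale at $\ell$. From (3), (b) and $r(uw)\ge0$ we get
$$d_\ell(u)\ \ge\ d_\ell(w)-\kappa(uw)\ \ge\ -(3h+1)\delta .$$
Symmetrically, every $v\in B$ that is heavy at $\ell$ satisfies $d_\ell(v)\le(3h+1)\delta$. These bounds hold even if $u$ or $v$ is itself stale.

Under $p^*$, a route $uzv$ through a hub of index $\ell$ has reduced cost
$$q_\ell(v)-q_\ell(u)+p^*(u)-p^*(v)=d_\ell(u)-d_\ell(v)\ \ge\ -(6h+2)\delta .$$
The one-arc routes have reduced cost $r\ge0$.

Take an optimal flow of the original instance. Its edges have slack zero, so they are stored. If one of them, $uv$, is missing from $H$, then it is flat and both its ends are heavy at its home $\ell$. Send its flow through the hub of their common cluster. By (3), that route has reduced cost $-\kappa(uv)\le(2h+1)\delta$.

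Lemma 2(c) now gives $\operatorname{gap}_H(p^*)\le(12h+4)\delta\le N\delta$. ∎

### Advancing a state

An accurate potential lets us move to a lower threshold without reading all edges. The procedure $\mathrm{Advance}(S,k,p,\beta,\theta')$ calls an edge *accepted* if $c^p(e)\le\theta'$. It calls a pair $(\ell,v)$ *suspect* if its walk in $S$ contains an edge with $c^p(e)>2\beta$. It performs these steps.

1. Find the suspect pairs. If there are at least $k$, return $S$ unchanged.
2. Form the set $X$ for $(S,k)$, and delete its edges that are not accepted.
3. Recompute the walks and references of the suspect pairs, in order of increasing walk length. Use (2) with the accepted edges.
4. For every vertex in a suspect pair, delete all stored edges at that vertex. Then store every accepted edge at that vertex that has a home, with its new home and key.

The output is always a state. Step 1 reads $nL$ walks, and step 2 handles at most $nk$ edges. Steps 3 and 4 scan the edges at fewer than $k$ pairs, spending $n^{o(1)}$ time per edge. The total time is $kn^{1+o(1)}$.

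**Lemma 6.** *Suppose that $\mu(\delta,\theta]<k$, that $\operatorname{err}(p)\le\beta$, that $0\le\delta\le\beta$, and that $N\beta\le\theta'\le\theta$. Suppose also that no edge has $|r(e)-\theta'|\le\beta$. Then $\mathrm{Advance}(S_\theta,k,p,\beta,\theta')$ returns $S_{\theta'}$.*

*Proof.* Since $|c^p-r|\le\beta$, the accepted edges are exactly those of $G_{\theta'}$. The walk of a suspect pair has an edge of slack greater than $\beta\ge\delta$, so the pair is stale. By Lemma 5(a), step 1 does not return.

The walk of any other pair uses only edges of slack at most $3\beta\le\theta'$. It survives in $G_{\theta'}$ and is still least. By induction on length, step 3 therefore makes all walks correct. Step 4 then makes the state correct on all edges it handles.

Consider an edge $uv$ stored in $S_\theta$ with neither end in a suspect pair. Its home and key do not change. If $r(uv)\le\theta'$, it correctly remains stored. Otherwise, both discrepancies in (3) have absolute value at most $3h\beta$, so
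$$\kappa(uv)>N\beta-6h\beta\ge(2h+1)\delta .$$
By Lemma 5(b), the edge lies in $X$, and step 2 deletes it. ∎

## 5. The algorithm

The procedure $\mathrm{Solve}(S,k)$ takes a state and a power of two, and returns a potential.

1. If $k=1$, return the tree potential of a spanning tree of the union of the walks in $S$. If that union is disconnected, return $0$.
2. Build $H=H(S,k)$.
3. Compute $p_1=\mathrm{Refine}(H,\mathrm{Solve}(S,k/2))$ and $\varepsilon=\operatorname{gap}_H(p_1)$.
4. Choose $t$ uniformly from $\{N^5+1,\dots,2N^5\}$. Put $\beta=2N\varepsilon$ and $\theta'=t\beta$.
5. Compute $S'=\mathrm{Advance}(S,k,p_1,\beta,\theta')$ and $p_2=\mathrm{Solve}(S',k/2)$.
6. Let $p$ be whichever of $p_1,p_2$ has the smaller gap in $H$. Return $\mathrm{Refine}(H,p)$.

States are not copied. Advance works in place and logs its writes, which are undone at the end of step 5. Each call thus leaves its input state unchanged.

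A call is *unlucky* if in step 4 we have $\beta>0$ and some edge satisfies $|r(e)-\theta'|\le\beta$. Each edge rules out at most three values of $t$. Conditioned on everything that happened earlier, a call is therefore unlucky with probability at most $3|E|/N^5\le n^2/N^5$.

**Lemma 7.** *Suppose that no call is unlucky. Let $\delta$ be finite, with $0\le\delta\le\theta$ and $\mu(\delta,\theta]<k$. Then $\mathrm{Solve}(S_\theta,k)$ returns a potential of error at most $2N^2\delta$.*

*Proof.* We use induction on $k$.

Let $k=1$. By Lemma 5(a), all edges of all walks have slack at most $\delta$. Every edge of the connected graph $G_\theta$ has a home, so its ends are joined by two walks with a common root. The union of the walks is therefore connected. The tree potential has error at most $n\delta$.

Let $k\ge2$. Lemma 5(c) gives $\operatorname{gap}_H(p^*)\le N\delta$. It suffices to prove
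$$\min\{\operatorname{gap}_H(p_1),\operatorname{gap}_H(p_2)\}\le3N^2\delta.\tag{4}$$
Indeed, Lemma 3 then shows that the output has gap at most $N\delta$, and Lemma 2(b) bounds its error by $2N^2\delta$.

If $\varepsilon\le N\delta$, then (4) holds whatever happens in step 5. So assume $\varepsilon>N\delta$. Lemma 2(b) gives $\operatorname{err}(p_1)\le2N\varepsilon=\beta$, and we have $\beta>\delta$.

Let $\delta_1$ be the least number in $[\delta,\theta]$ with $\mu(\delta_1,\theta]<k/2$. It exists and is finite, because $s\mapsto\mu(s,\theta]$ is a right-continuous step function that vanishes once $s\ge\min\{\theta,\max_e r(e)\}$.

By induction, the first recursive call returns a potential of error at most $2N^2\delta_1$. By Lemma 2(a), its gap in $H$ is at most $N\delta+2N^2\delta_1\le3N^2\delta_1$. Lemma 3 gives
$$0<\varepsilon\le3\delta_1/N^7 .$$
Consequently
$$\delta<N\beta\le\theta'\le4N^6\varepsilon\le12\delta_1/N<\delta_1\le\theta .$$

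All hypotheses of Lemma 6 now hold, so $S'=S_{\theta'}$. The minimality of $\delta_1$ gives $\mu(\theta',\theta]\ge k/2$, and hence $\mu(\delta,\theta']<k/2$. By induction, $\operatorname{err}(p_2)\le2N^2\delta$. Lemma 2(a) gives $\operatorname{gap}_H(p_2)\le3N^2\delta$, which proves (4). ∎

### Proof of Theorem 1

One *attempt* proceeds as follows. Draw the random orders and build $S_\infty$ from (2), in $n^{2+o(1)}$ time. Give up if some edge has no home. Otherwise compute $p=\mathrm{Solve}(S_\infty,k_0)$.

Then check that $c^p\ge0$ on $E$, and use the solver to look for an integral flow for the original demands on the tight edges. If both checks succeed, output this flow and $p$. Complementary slackness shows that any output is optimal. We repeat attempts until one succeeds.

**Success probability.** Fewer than $k_0\le n^2$ calls reach step 4. So some call is unlucky with probability at most $n^4/N^5\le1/n$. With probability at least $0.9-2/n\ge1/2$, no call is unlucky and both parts of Lemma 4 hold.

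In that event, Lemma 7 with $\delta=0$ and $\theta=\infty$ gives $\operatorname{err}(p)=0$. Thus $p$ is optimal for the perturbed demands, and hence for the original ones. The attempt succeeds.

**Time.** Apart from its recursive calls, a call with parameter $k$ takes $kn^{1+o(1)}$ operations and $O(\log n)$ solver calls. Each solver instance has at most $4nLk$ arcs, costs of size $n^{O(1)}$, and demands of size $O(nU)$. The call therefore costs $kn^{1+o(1)}\log(2U)$.

There are $k_0/k$ calls with parameter $k$, and $O(\log n)$ values of $k$. An attempt thus takes time
$$k_0\,n^{1+o(1)}\log(2U)=n^{2+o(1)}\log(2U).$$

**Size of numbers.** References and arc costs are signed sums of at most $h$ input costs. Every potential returned is zero or a tree potential, so its values are signed sums of at most $Nh$ input costs.

Every other real is a combination of $O(1)$ input costs, references and tree-potential values, with integer coefficients of size $n^{O(1)}$. Such multiples are formed by doubling. In particular, on rational inputs all numbers have polynomial bit length. ∎

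## 6. Consequences

**Corollary 8.** *The following problems with real costs have Las Vegas algorithms with the stated expected times.*

*(a) Maximum-weight matching and minimum-cost perfect matching in an $n$-vertex bipartite graph: $n^{2+o(1)}$.*

*(b) Uncapacitated minimum-cost flow in an $n$-vertex digraph without parallel arcs or negative cycles, with integer demands bounded by $U$: $n^{2+o(1)}\log(2U)$.*

*Proof.* To forbid edges in a transportation instance with total supply $T$, give them cost $1+2T\max|c|$, where the maximum is over the allowed edges. An integral optimum avoids them whenever this is possible. This handles perfect matching. For maximum-weight matching, pad the two sides to equal size. Use cost $-\max\{w(e),0\}$ on edges and $0$ on non-edges.

For (b), discard loops and let $Z=1+\sum_v|b(v)|$. Replace each vertex $v$ by a source $v^-$ of supply $Z$ and a sink $v^+$ of demand $Z+b(v)$. Allow the edge $v^-v^+$ at cost $0$, and the edge $u^-v^+$ at cost $c(uv)$ for each arc $uv$. Flows of this instance correspond, at equal cost, to original flows with outflow at most $Z$ at every vertex. If the original instance is feasible, it has an acyclic optimal flow, which satisfies this bound. ∎

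The improvement also reaches a problem with no real numbers in its input. Give each edge of a bipartite graph a rank in $\{1,\dots,n^2\}$. A *rank-maximal matching* has as many edges of rank 1 as possible, then as many of rank 2 as possible, and so on. Irving et al. [15] find one in $O(\min\{n+C,C\sqrt n\}\,m)$ time, where $C$ is the largest rank used. This is cubic for dense graphs with many ranks.

**Corollary 9.** *A rank-maximal matching can be found with high probability in $n^{2+o(1)}$ time on an ordinary word RAM.*

*Proof.* Give an edge of rank $s$ the weight $\Lambda^{-s}$, for a sufficiently large $\Lambda$, and simulate Corollary 8(a). Every real that occurs has the form $\sum_sa_s\Lambda^{-s}$ with integers $|a_s|\le n^{O(1)}$. Its sign is the sign of its first nonzero coefficient.

Call input costs, references and tree-potential values *basic*. Each basic number is obtained from zero, or from an earlier basic number, by changing at most $h$ coefficients. Every other number is an integer combination of $O(1)$ basic ones, and we keep it in that form.

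Choose a prime $P=n^{O(1)}$ larger than all coefficients, and independent uniform residues $\rho_s$ modulo $P$. Store each basic number in a persistent complete binary tree whose leaves hold the coefficients $a_s$. Each node holds the fingerprint $\sum a_s\rho_s\bmod P$ over its interval. Path copying creates a basic number in $O(h\log n)$ time.

Fingerprints are linear. We can therefore find the first nonzero coefficient of a combination in $O(\log n)$ time, by descending its $O(1)$ trees together. A fixed nonzero subvector has fingerprint zero with probability $1/P$.

Run $O(\log n)$ attempts, and stop if their time bound is exceeded. The error-free execution is independent of the $\rho_s$ and makes $n^{2+o(1)}$ fingerprint tests. For a large enough polynomial $P$, a union bound shows that the simulation follows it with high probability. ∎

**Scope.** The algorithm is randomized, and its running time depends on the size of the demands. It gives no improvement for graphs with $n^{1+o(1)}$ edges. This paper does not settle the deterministic complexity of assignment, or the complexity of transportation with arbitrary real demands.
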